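\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\df}{\mathsf{f}}
\newcommand{\dw}{\mathsf{w}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{A sharp Jump Inequality for the quenched Invariance Principle\\ of reversible Markov Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

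\begin{document}
\maketitle

\begin{abstract}
We study the additive functionals of Kipnis--Varadhan type of an arbitrary stationary reversible Markov process. The main example is the position of a symmetric diffusion in a degenerate random medium. We prove that, after discarding some dyadic time scales, the remaining ones form intervals on each of which the quenched law is $\eps$-close to a single Brownian motion. For finite dimensional distributions the expected number of discarded scales is at most $C_dK\eps^{-2}$, where $K$ is the energy of the functional, and this order is optimal. No ellipticity, mixing or ergodicity is assumed. Consequences include a homogenization theorem for arbitrary deterministic coefficients, and an invariance principle along a set of scales of density one for media without first moments. The proof rests on an approximate monotonicity formula for a Feynman--Kac function.
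\end{abstract}

\section{Description of the Main Result}

Let $X$ be the minimal diffusion on $\R^d$, started at the origin, with formal generator
\begin{equation}\label{eq:gen}
L^\omega u=\nabla\cdot(a^\omega\nabla u),\qquad a^\omega(x)=a(\tau_x\omega).
\end{equation}
Here $\{\tau_x\}_{x\in\R^d}$ is a measurable, measure preserving action on a countably generated probability space $(\Omega,\mathcal G,\mu)$, and $a$ is a random symmetric matrix. We shall refer to two conditions:
\begin{itemize}
\item[$(a.1)$] $\lambda|\xi|^2\le\xi\cdot a\xi\le\Lambda|\xi|^2$, where $\lambda^{-1}(\tau_x\omega)$ and $\Lambda(\tau_x\omega)$ are almost surely locally bounded in $x$;
\item[$(a.2)$] $\E_\mu[\Lambda]<\infty$.
\end{itemize}
The first one is qualitative, and no constant below depends on it.

For uniformly elliptic ergodic media the invariance principle goes back to \cite{PV,Kozlov,Osada}. Chiarini and Deuschel \cite{CD}, following the lattice result \cite{ADS}, proved it for almost every $\omega$ when $\Lambda\in L^p$ and $\lambda^{-1}\in L^q$ with $1/p+1/q<2/d$. They recorded the conjecture that $p=q=1$ is enough. On the lattice, Bella and Sch\"affner \cite{BS} reached $1/p+1/q<2/(d-1)$, and beyond this range the corrector need not be uniformly sublinear \cite{BCKW}. First moments suffice for planar conductances \cite{Biskup} and for periodic potentials \cite{BM}, while moments of order less than one do not \cite{BBT}. For general reversible processes, the invariance principle in probability is due to Kipnis and Varadhan \cite{KV} and to De Masi, Ferrari, Goldstein and Wick \cite{DFGW}. Quenched versions under reinforced spectral conditions are in \cite{DL,CP}. Biskup \cite{Bdet} treats deterministic conductances which satisfy the conclusion of the ergodic theorem.

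None of these theorems says anything about a finite range of times. Rates of convergence require mixing assumptions, see \cite{Mourrat,AKM}, since already ergodic averages can converge arbitrarily slowly. For martingales and ergodic averages there is a universal substitute for a rate: the expected number of oscillations of size $\eps$ is $O(\eps^{-2})$ \cite{Lepingle,Bourgain,JKRW}. We show that the quenched invariance principle obeys an inequality of the same kind, with the same exponent.

The Euclidean structure of the medium plays no role in this inequality, so we state it abstractly. Let $(\Omega,\mathcal G,\mu)$ be a countably generated probability space. Let $(\omega_t,X_t)$ be a measurable process in $\Omega\times\R^d$, which under $\PR^\omega$ starts from $(\omega,0)$, and let $V\in L^2(\mu;\R^d)$. Put $\PR=\int\PR^\omega\,d\mu$ and assume:
\begin{itemize}
\item[$(b.1)$] $X$ is right continuous and, given the past at time $s$, $(\omega_{s+\cdot},X_{s+\cdot}-X_s)$ has law $\PR^{\omega_s}$;
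\item[$(b.2)$] under $\PR$ the triples $(\omega_0,\omega_t,X_t)$ and $(\omega_t,\omega_0,-X_t)$ have the same law, and the semigroup $\mathbf P_t=e^{t\mathbf L}$ of $\omega_t$ is strongly continuous on $L^2(\mu)$;
\item[$(b.3)$] $\E|X_t|^2\le Kt$ for all $t>0$, and $\|(-\mathbf L)^{-1/2}V\|_{L^2(\mu)}^2\le K$.
\end{itemize}
We study the functional $A$ and its rescalings,
\[
A_t=X_t+\int_0^tV(\omega_s)\,ds,\qquad A^k_s=2^{-k/2}A_{2^ks},\quad s\in[0,1],\ k\in\Z .
\]

\begin{remark}
The case $X=0$ is the setting of \cite{KV}. The case $V=0$ is that of \cite{DFGW}, which includes random conductance models with finite mean and tagged particles in symmetric exclusion. It also includes \eqref{eq:gen} under $(a.1)$ and $(a.2)$, with $K=2\E_\mu[\tr a]$, see Lemma \ref{lem:diff}. Another example, with $K=1$, is $X_t=f(\omega_t)-f(\omega_0)$, where $\omega_t$ is the rate one simple random walk on any finite graph and $f$ is $1$-Lipschitz.
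\end{remark}

We use two distances between the laws of processes $Y,Y'$ indexed by $[0,1]$:
\[
\df(Y,Y')=\sup\frac{\bigl|\E e^{i\sum_j\xi_j\cdot Y_{s_j}}-\E e^{i\sum_j\xi_j\cdot Y'_{s_j}}\bigr|}{1+(\sum_j|\xi_j|)^2},\qquad
\dw(Y,Y')=\inf\E\Bigl[1\wedge\sup_{s\le1}|Y_s-Y'_s|\Bigr].
\]
The supremum runs over finite families of times $s_j$ and vectors $\xi_j$, and the infimum over couplings. Let $B^D$ be the centered Brownian motion with covariance matrix $D\ge0$. For $\dd\in\{\df,\dw\}$ we say that $Y$ is \emph{$(\eps,\theta)$-close} to $B^D$ if
\[
\dd(Y/\sigma,B^D/\sigma)\le\eps,\qquad\text{where }\sigma^2=\theta+\tr D .
\]
So $\eps$ is a relative error whenever the diffusivity is at least $\theta$.

\begin{theorem}\label{thm:main}
Assume $(b.1)$, $(b.2)$ and $(b.3)$. Let $\eps\in(0,1]$, $\theta>0$, and let $(\dd,\kappa)$ be $(\df,2)$ or $(\dw,12)$. There is a random variable $N$ on $\Omega$ with
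\begin{equation}\label{eq:main}
\E_\mu[N]\le C_d\,\eps^{-\kappa}\,\frac K\theta
\end{equation}
such that the following holds for $\mu$-almost all $\omega$. One can remove at most $N(\omega)$ integers from $\Z$, and assign a matrix $D_I\ge0$ to each remaining maximal interval $I$, so that under $\PR^\omega$
\[
A^k\ \text{ is $(\eps,\theta)$-close to }\ B^{D_I}\qquad\text{for all }k\in I .
\]
The constant $C_d$ depends only on the number $d$ of components of $A$.
\end{theorem}

The theorem bounds at once the number of scales at which $A$ is not Brownian and the number of times its covariance changes. For $\df$ the bound \eqref{eq:main} is optimal both in $\eps$ and in $K/\theta$, see Section \ref{sec:sharp}. We do not claim that the exponent $12$ is optimal.

\begin{remark}
Let $\eps_k(\omega)$ be the infimum of the $\eps$ for which $A^k$ is $(\eps,1)$-close in $\df$ to some Brownian motion. Integrating \eqref{eq:main} gives $\E_\mu\sum_k(1\wedge\eps_k)^r\le C_{d,r}K$ for every $r>2$. Thus the distance to the family of all Brownian motions obeys a summability bound which is the same for all media. Only the drift of the covariance can be arbitrarily slow.
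\end{remark}

Since the constant is universal, stationarity can be dispensed with.

\begin{corollary}[Deterministic media]\label{cor:det}
Let $a(x)$ be any measurable, symmetric, locally bounded and locally uniformly elliptic matrix field. Let $Q$ be a cube of side $R$, let $3Q$ be the concentric open cube of side $3R$, and let $K$ be the average of $\tr a$ over $3Q$. Then the conclusion of Theorem \ref{thm:main} holds for the displacement of the diffusion started at $x\in Q$ and stopped on leaving $3Q$. Here $\mu$ is the uniform law of $x\in Q$, and $\Z$ is replaced by $\{k:2^k\le R^2/\theta\}$.
\end{corollary}

As with ergodic averages, the finiteness of $N$ contains the limit theorems. Part (i) below answers, in continuous time, the question in \cite[Remark 1.7]{KV}. Part (ii) is the conjecture recorded in \cite{CD}.

\begin{corollary}[Limits]\label{cor:lim}
\begin{itemize}
\item[(i)] Assume $(b.1)$--$(b.3)$. For $\mu$-almost all $\omega$, the law of $(t^{-1/2}A_{ts})_{s\le1}$ under $\PR^\omega$ converges in $\dw$ to a Brownian motion as $t\to\infty$, and to a Brownian motion as $t\to0$.
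\item[(ii)] For \eqref{eq:gen} in an ergodic medium satisfying $(a.1)$ and $(a.2)$, the limiting covariance as $t\to\infty$ is deterministic. It is positive definite if $\E_\mu[\lambda^{-1}]<\infty$.
\end{itemize}
\end{corollary}

The linear dependence on $K/\theta$ lets us go below first moments, where the effective diffusivity may vanish or be infinite. Let $r_k(\omega)$ be the largest median of $\sup_s|A^k_s|$ under $\PR^\omega$. Measure the distance to a nonzero Brownian motion, in the best normalization, by
\[
\beta_k(\omega)=\inf\{\dw(A^k/\sigma,B^D):\ \sigma>0,\ \tr D=1\}.
\]
Put $\Phi_\gamma(s)=s/\log^\gamma(e+s)$, $\Gamma_+=\int_{|x|<1}\Lambda(\tau_x\omega)\,dx$ and $\Gamma_-=\int_{|x|<1}\lambda^{-1}(\tau_x\omega)\,dx$.

\begin{theorem}\label{thm:below}
\begin{itemize}
\item[(i)] Under $(b.1)$--$(b.3)$, for all $\eps\in(0,1]$ and $r>0$,
\[
\E_\mu\,\#\{k\in\Z:\ \beta_k>\eps,\ r_k\ge r\}\le C_d\,\eps^{-14}K/r^2 .
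\]
\item[(ii)] Assume $(a.1)$, and $\E_\mu[\Phi_\alpha(\Gamma_+)+\Phi_\gamma(\Gamma_-)]<\infty$ for some $\alpha,\gamma\ge0$ with $\alpha+\gamma<1$. Then, for $\mu$-almost all $\omega$, the diffusion \eqref{eq:gen} does not explode and, for $A=X$, $\beta_k(\omega)\to0$ along a subset of $\mathbb N$ of density one.
\end{itemize}
\end{theorem}

By (i), a reversible motion whose typical squared displacement is at least $t/(\log t)^\gamma$ with $\gamma<1$ is Brownian along a set of scales of density one. This is false for every $\gamma>1$, see Section \ref{sec:sharp}. We do not claim that the condition $\alpha+\gamma<1$ in (ii) is optimal.

\paragraph{Description of the method.}
We never use the corrector. At time scale $t$ we use the massive corrector $\chi_t$ of \cite{KV}, which turns $A$ into a martingale with quadratic variation $2\int H_t^2\,ds$. The errors are square summable over the scales. The difficulty is that $H_t^2$ changes with $t$ and is bounded only in $L^1$.

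We replace $H_t^2$ by the bounded function
\[
\rho_t=(1+H_t^2-tL)^{-1}1,
\]
which is the quenched Laplace transform of the quadratic variation at an exponential time. Our main estimate, Proposition \ref{prop:key}, states that $t\partial_t\rho_t$ equals $-t|\nabla\rho_t|^2$ up to a divergence and controlled errors. Integrating this identity shows that $\rho_t$ is almost constant along the path at all but boundedly many scales, and this forces the quadratic variation to be almost linear. The same identity shows that $t\mapsto\rho_t$ oscillates no more than a martingale does.

Charging bad scales to the increments of a bounded quantity is the principle of quantitative differentiation \cite{Dorronsoro}, and of the variational approach to homogenization \cite{AKM}. We also borrow the forward--backward decomposition \cite{LZ,NPSS}, the duality argument behind Hansson's capacitary inequality \cite{Hansson}, Rota's reversed martingale \cite{Rota}, and cable systems \cite{Varopoulos}.

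Section \ref{sec:apriori} contains the a priori estimates, for Brownian motion on a finite network. Section \ref{sec:count} proves Theorem \ref{thm:main} for networks. Section \ref{sec:proof} passes to general processes and gives the examples. Section \ref{sec:diff} contains the applications. Constants $c,C$ depend only on $d$ unless stated otherwise.

\section{A priori estimates on networks}\label{sec:apriori}

\subsection{Notation and Basic Definitions}

A \emph{network} is a finite graph, with loops and multiple edges allowed, whose edges are oriented copies of an interval $[0,\ell]$. It carries a probability measure $m$ which is a positive multiple of length on each edge. We write $\av u=\int u\,dm$ and $\|u\|^2=\av{u^2}$, and a prime denotes the derivative along the edges. Let $\cH$ be the space of continuous functions with $u'\in L^2$, and put
\[
\|u\|_t^2=\av{u^2+t\,u'^2}.
\]
A function $J$ which is $H^1$ on each edge is \emph{balanced} if $\av{Ju'}=-\av{J'u}$ for all $u\in\cH$. This is Kirchhoff's condition at the vertices. It is preserved under multiplication by elements of $\cH$.

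Let $Lu=u''$, with domain the $u\in\cH$ such that $u'$ is balanced. Put $P_t=e^{tL}$ and $R_t=(1-tL)^{-1}$. Let $Z$ be the corresponding diffusion, with law $\PR_z$ when started from $z$ and $\PR_m$ in equilibrium. We denote by $\int_{Z[0,s]}J$ the increment, along the lifted path, of a primitive of $J$ on the universal cover. If $J$ is balanced, then by It\^o's formula \cite{FS}, \cite[Chapter 5]{FOT},
\begin{equation}\label{eq:ito}
\int_{Z[0,s]}J-\int_0^sJ'(Z_u)\,du\quad\text{is a martingale with quadratic variation }2\int_0^sJ^2(Z_u)\,du .
\end{equation}

We fix $F$, constant on each edge, and a balanced $W$ with $W'$ bounded. In this section they are real valued. We consider
\begin{equation}\label{eq:netA}
A_s=\int_{Z[0,s]}F+\int_0^sW'(Z_u)\,du,\qquad K=\|F\|^2+\|W\|^2 .
\end{equation}
The following known inequality will be used both on networks and in general.

\begin{lemma}\label{lem:max}
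Under $(b.1)$ and $(b.2)$, if $\E|X_t|^2\le Kt$ for all $t$, then $\E\sup_{s\le t}|X_s|^2\le CKt$.
\end{lemma}

\begin{proof}
Let $h=t2^{-n}$, $x_j=X_{jh}-X_{(j-1)h}$ and $v(\omega)=\E^\omega X_h$. The variables $x_j-v(\omega_{(j-1)h})$ are martingale differences. By reversibility, so are the $x_j+v(\omega_{jh})$ in reversed order. Each has second moment at most $Kh$. The sum of both over $j\le i$ equals $2X_{ih}+v(\omega_{ih})-v(\omega_0)$. Apply Doob's inequality, bound $\max_i|v(\omega_{ih})|^2$ by the sum over $i$, and let $n\to\infty$.
\end{proof}

\subsection{Massive correctors}

A dot denotes $t\partial_t$, and we often omit the index $t$. Let $\varphi_t\in\cH$ minimize $\av{(F+u')^2+u^2/t}$. Then $F+\varphi'$ is balanced, with derivative $\varphi/t$. Differentiating this equation in $t$ gives $\dot\varphi=R_t\varphi$. The minimum value lies in $[0,\|F\|^2]$, and applying $t\partial_t$ to it gives $-\|\varphi\|^2/t$. In particular $\varphi_t\to0$ in $L^2$ as $t\to0$.

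Let $\eta_t$ be the minimizer with $W$ in place of $F$, and put
\[
\chi=\varphi+\eta,\qquad \bar\chi=|\varphi|+|\eta|,\qquad \psi=\dot\chi=R_t\chi,\qquad G=F+\varphi',\qquad H=G+\eta' .
\]
The preceding remarks give
\begin{equation}\label{eq:chi}
\int_0^\infty\|\bar\chi_t\|^2\frac{dt}{t^2}\le2K,\qquad
\bar\chi_t\le\int_0^tR_s\bar\chi_s\,\frac{ds}s,\qquad
\|\psi\|_t\le\|\bar\chi\|,\qquad \|H\|^2\le CK .
\end{equation}
The functions $G$, $H$ and $\psi'$ are balanced, and
\begin{equation}\label{eq:der}
G'=\varphi/t,\qquad H'=\chi/t-W',\qquad \psi''=(\psi-\chi)/t,\qquad \dot H=\psi' .
\end{equation}
By \eqref{eq:ito} with $J=H$,
\begin{equation}\label{eq:mart}
M^{(t)}_s=A_s+\chi_t(Z_s)-\chi_t(Z_0)-\frac1t\int_0^s\chi_t(Z_u)\,du
\end{equation}
is a continuous martingale with quadratic variation $[M^{(t)}]_s=2\int_0^sH_t^2(Z_u)\,du$.

\subsection{Hardy and capacitary inequalities}

For bounded $g\ge0$ let $\rho=\rho[g]$ be the solution in the domain of $L$ of
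\begin{equation}\label{eq:FK}
(1+g)\rho-t\rho''=1,\qquad\text{that is,}\qquad
\rho(z)=\E_z\exp\Bigl(-\frac1t\int_0^Tg(Z_s)\,ds\Bigr).
\end{equation}
Here $T$ is an independent exponential time with mean $t$. Note that $0<\rho\le1$.

\begin{lemma}\label{lem:hardy}
For all $u\in\cH$ we have $\av{(g\rho^2+t\rho'^2)u^2}\le4\|u\|_t^2$.
\end{lemma}

\begin{proof}
Testing \eqref{eq:FK} with $\rho u^2$ gives $\av{(g\rho^2+t\rho'^2)u^2}\le\av{u^2}-2t\av{\rho\rho'uu'}$. Now use $2|\rho\rho'uu'|\le\frac12\rho'^2u^2+2u'^2$.
\end{proof}

The next lemma takes the place of the sublinearity of the corrector.

\begin{lemma}\label{lem:cap}
Let $y>0$, and let $p_t(z)$ be the $\PR_z$-probability that $Z$ enters $O_t=\{\bar\chi_t>y\sqrt t\}$ before $T$. Then $p_t\in\cH$, $p_t=1$ on $O_t$, and
\begin{equation}\label{eq:p}
\|p_t\|_t^2\le\av{p_t},\qquad t\av{p_t'^2u^2}\le4\|u\|_t^2\quad\text{for }u\in\cH .
\end{equation}
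For every choice of $t_k\in[2^k,2^{k+1}]$ we have $\sum_k\av{p_{t_k}}\le CK/y^2$. Consequently $\int_0^\infty\av{p_t}\,dt/t\le CK/y^2$.
\end{lemma}

\begin{proof}
Let $p^n=1-\rho[n1_{O_t}]$. Then $p^n=R_t\nu$, where $\nu=n1_{O_t}(1-p^n)\ge0$. Hence $\|p^n\|_t^2=\av{\nu p^n}\le\av\nu=\av{p^n}$. Since $O_t$ is open, $p^n$ increases to $p_t$, and so converges weakly in $\cH$. Lemma \ref{lem:hardy} and lower semicontinuity give \eqref{eq:p}.

Fix $n$ and a finite set of indices $k$. Let $\nu_k$ be the function $\nu$ for $t=t_k$, and let $S=\sum_k\av{\nu_k}$. Since $\nu_k$ vanishes outside $O_{t_k}$, \eqref{eq:chi} and the Cauchy--Schwarz inequality give
\[
yS\le\sum_kt_k^{-1/2}\av{\nu_k\bar\chi_{t_k}}\le\int_0^\infty\av{\bar\chi_sf_s}\frac{ds}s
\le\Bigl(2K\int_0^\infty\|f_s\|^2ds\Bigr)^{1/2},
\]
where $f_s=\sum_{k:\,t_k\ge s}t_k^{-1/2}R_s\nu_k$. By the spectral theorem $\int_0^tR_s^2\,ds=tR_t$. As $R_{t_k}\nu_k\le1$,
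\[
\int_0^\infty\|f_s\|^2ds\le2\sum_{k\le l}\sqrt{t_k/t_l}\,\av{\nu_lR_{t_k}\nu_k}\le CS .
\]
Therefore $S\le CK/y^2$, and we let $n\to\infty$. For the last claim take $t_k=2^{k+r}$ and integrate over $r\in[0,1]$.
\end{proof}

\subsection{The monotonicity formula}

From now on $\rho_t=\rho[H_t^2]$. By \eqref{eq:der} the map $t\mapsto H_t$ is smooth with values in $L^\infty$. Hence $t\mapsto\rho_t$ is smooth with values in the domain of $L$.

\begin{proposition}\label{prop:key}
We can write $\dot\rho_t=J_t'+b_t$ with $J_t$ balanced, in such a way that
\[
e(t)^2:=t\|\rho_t'\|^2+\|\dot\rho_t\|_t^2+\frac1t\|J_t\|^2+\av{|b_t|}
\qquad\text{satisfies}\qquad\int_0^\infty e(t)^2\,\frac{dt}t\le CK .
\]
\end{proposition}

\begin{proof}
Take $p=p_t$ from Lemma \ref{lem:cap} with $y=1$, and put
\[
\cA=\|\bar\chi\|^2/t+\av p,\qquad \cD=t\|\rho'\|^2 .
\]
We know that $\int_0^\infty\cA\,dt/t\le CK$, that $\|\psi\|_t^2\le t\cA$ and that $\|p\|_t^2\le\cA$.

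\emph{Step 1: an identity.} Differentiating \eqref{eq:FK} gives
\begin{equation}\label{eq:E}
(1+H^2)\dot\rho-t\dot\rho''=t\rho''-2\rho H\psi' .
\end{equation}
Testing with $\dot\rho$ we find $\|\dot\rho\|_t^2+\|H\dot\rho\|^2\le\frac12\cD+\frac12\|\dot\rho\|_t^2+\|H\dot\rho\|^2+\|\psi'\|^2$, so that
\begin{equation}\label{eq:rhodot}
\|\dot\rho\|_t^2\le\cD+2\cA .
\end{equation}
Next multiply \eqref{eq:E} by $\rho$ and substitute $(1+H^2)\rho=1+t\rho''$. The potential disappears, and
\begin{equation}\label{eq:id}
\dot\rho=t\bigl(\rho\dot\rho'-\dot\rho\rho'+\rho\rho'\bigr)'-t\rho'^2-2\rho^2H\psi' .
\end{equation}

\emph{Step 2: the last term is almost a divergence.} The function $U=\psi G+\eta\psi'$ is balanced, and \eqref{eq:der} gives $U'=H\psi'+\chi(\psi-\eta)/t$. Put $\zeta=\rho(1-p)$. Then
\begin{equation}\label{eq:split}
\rho^2H\psi'=(\zeta^2U)'-2\zeta'\zeta U-\zeta^2\chi(\psi-\eta)/t+(\rho^2-\zeta^2)H\psi' .
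\end{equation}
We claim that
\begin{equation}\label{eq:U}
\|\zeta U\|^2\le Ct\cA .
\end{equation}
Where $\zeta\neq0$ we have $|\varphi|,|\eta|\le\sqrt t$. Hence $\|\zeta\eta\psi'\|^2\le t\cA$. For the other part of $U$ let $u=\zeta\psi$. Lemma \ref{lem:hardy} and \eqref{eq:p} give $\|uH\|+\|u\|_t\le C\|\psi\|_t$. Writing $G=H-\eta'$ and integrating by parts,
\[
\|uG\|^2=\av{u^2GH}+\av{\eta\,(2uu'G+u^2\varphi/t)}
\le\|uG\|\bigl(\|uH\|+2\sqrt t\,\|u'\|\bigr)+\|u\|^2 .
\]
Thus $\|uG\|\le C\|\psi\|_t$, which proves \eqref{eq:U}.

We now bound the $L^1$ norms of the last three terms of \eqref{eq:split}. Since $t\|\zeta'\|^2\le2\cD+2\cA$, the first is at most $C\sqrt{(\cD+\cA)\cA}$. The second is at most $2\cA$. Since $0\le\rho^2-\zeta^2\le2\rho p$, Lemma \ref{lem:hardy} bounds the third by $2\|H\rho p\|\,\|\psi'\|\le4\cA$.

\emph{Step 3: conclusion.} We have shown that $\dot\rho=J'+b$, with
\[
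J=t(\rho\dot\rho'-\dot\rho\rho'+\rho\rho')-2\zeta^2U,\qquad \av{|b+t\rho'^2|}\le\tfrac12\cD+C\cA .
\]
The function $J$ is balanced. By \eqref{eq:rhodot}, \eqref{eq:U} and Lemma \ref{lem:hardy} with $u=\dot\rho$, we have $\|J\|^2\le Ct(\cD+\cA)$. Hence $e^2\le C(\cD+\cA)$. Since $\av{J'}=0$,
\[
\tfrac12\cD\le C\cA+t\partial_t\av{1-\rho}.
\]
Finally $0\le\av{1-\rho}=\av{H^2\rho}\le CK$, and we integrate against $dt/t$.
\end{proof}

\subsection{Quadratic variation and jumps}

Put $v_t=1/\rho_t-1\ge0$ and
\[
\Delta_t=\sup_{s\le t}\Bigl|\frac1t\int_0^s\bigl(H_t^2(Z_u)-v_t(Z_0)\bigr)\,du\Bigr| .
\]

\begin{lemma}\label{lem:qv}
$\E_m[\,1\wedge\Delta_t^2\,;\ \rho_t(Z_0)\ge1/2\,]\le Ce(t)^2$.
\end{lemma}

\begin{proof}
Let $O=\sup_{s\le t}|\rho(Z_s)-\rho(Z_0)|$. As $\E_m|\rho(Z_s)-\rho(Z_0)|^2\le2s\|\rho'\|^2$, Lemma \ref{lem:max} gives $\E_mO^2\le Ce^2$. So we may restrict to the event $\{\rho(Z_0)\ge1/2,\ O<1/4\}$. On it, the first time $\tau$ at which $\rho(Z)\le1/4$ exceeds $t$.

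Let $\mathcal N$ be the martingale \eqref{eq:ito} for $J=\rho'/\rho$. Equation \eqref{eq:FK} reads $H^2=v+t(J'+J^2)$. Therefore
\[
\frac1t\int_0^s(H^2-v)(Z_u)\,du=\log\frac{\rho(Z_s)}{\rho(Z_0)}-\mathcal N_s+\int_0^sJ^2(Z_u)\,du ,
\]
and on our event
\[
\Delta_t\le CO+\sup_{s\le t}|\mathcal N_{s\wedge\tau}|+16\int_0^t\rho'^2(Z_u)\,du .
\]
The first two terms have second moment at most $Ce^2$. The third has mean at most $16e^2$, and $1\wedge x^2\le x$ for $x\ge0$.
\end{proof}

For a finite sequence $u=(u_k)$ let $\cJ_\delta(u)$ be the largest $n$ for which there are $i_1<j_1\le i_2<j_2\le\dots\le i_n<j_n$ with $|u_{j_l}-u_{i_l}|>\delta$ for all $l$. Clearly
\begin{equation}\label{eq:J}
\cJ_{\delta+\delta'}(u+\tilde u)\le\cJ_\delta(u)+\cJ_{\delta'}(\tilde u),\quad
\cJ_\delta(u)\le\frac1\delta\sum_k|u_{k+1}-u_k|,\quad
\cJ_\delta(u)\le\frac4{\delta^2}\sum_ku_k^2 .
\end{equation}
If $u$ is a martingale or a reversed martingale, then $\E\cJ_\delta(u)\le4\delta^{-2}\max_k\E u_k^2$. To see this, stop each time $u$ has moved by more than $\delta/2$ and use the orthogonality of the increments.

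\begin{proposition}\label{prop:jump}
Let $t_k\in[2^k,2^{k+1}]$ for $k_0\le k\le k_1$, and let $\delta\le1$. Then $\av{\cJ_\delta((\rho_{t_k})_k)}\le CK/\delta^2$.
\end{proposition}

\begin{proof}
All integrals in $s$ are restricted to $[t_{k_0},t_{k_1}]$. Write $\dot\rho_s=P_sb_s+c_s$, where $c_s=P_sJ_s'+(1-P_s)\dot\rho_s$. Since $J_s$ is balanced, $\|(-L)^{-1/2}J_s'\|\le\|J_s\|$. The spectral theorem then gives
\begin{equation}\label{eq:c}
\|(-sL)^{1/2}c_s\|+\|(-sL)^{-1/2}c_s\|\le Ce(s).
\end{equation}
Hence $|\av{c_sc_{s'}}|\le C\sqrt{s/s'}\,e(s)e(s')$ for $s\le s'$. By Young's inequality, $w=\int c_s\,ds/s$ satisfies $\|w\|^2\le CK$. For $t=t_k$ we have
\begin{equation}\label{eq:dec}
\rho_{t_{k_1}}-\rho_t=\int_{s\ge t}P_sb_s\frac{ds}s+\Bigl(\int_{s\ge t}(1-P_t)c_s\frac{ds}s-\int_{s<t}P_tc_s\frac{ds}s\Bigr)+P_tw .
\end{equation}
The total variation in $k$ of the first term has mean at most $CK$. By \eqref{eq:c}, the $L^2$ norm of the second term is at most $C\int\min(s/t,t/s)^{1/2}e(s)\,ds/s$. The squares of these norms therefore sum over $k$ to at most $CK$.

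For the third term, $(P_{t_k}w)(Z_{t_k})=\E_m[w(Z_0)\mid Z_u,\,u\ge t_k]$ is a reversed martingale, and
\[
\sum_k\E_m\bigl|(P_{t_k}w)(Z_{t_k})-(P_{t_k}w)(Z_0)\bigr|^2\le2\sum_k\|(-t_kL)^{1/2}P_{t_k}w\|^2\le C\|w\|^2 .
\]
Evaluate \eqref{eq:dec} at $Z_0$, and apply \eqref{eq:J} and the martingale bound.
\end{proof}

\section{Martingales and the counting of scales}\label{sec:count}

\subsection{Martingales with almost linear quadratic variation}

The following is a quantitative form of the martingale invariance principle. For matrices, $|\cdot|$ is the operator norm.

\begin{lemma}\label{lem:clt}
Let $M$ be a continuous martingale in $\R^d$ with $M_0=0$, let $D\ge0$ with $\tr D\le1$, and put $\Delta=\sup_{s\le1}|[M]_s-sD|$. Suppose that $\E[1\wedge\Delta]\le\delta$ and $\E[1\wedge\sup_{s\le1}|Y_s-M_s|]\le\delta$. Then
\[
\df(Y,B^D)\le C\delta,\qquad \dw(Y,B^D)\le C\delta^{1/6}.
\]
\end{lemma}

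\begin{proof}
We may assume $\delta\le1$. Both distances from $Y$ to $M$ are at most $C\delta$, so we may take $Y=M$.

Let $\mathcal N_s=\sum_j\xi_j\cdot M_{s\wedge s_j}$ and $x=\sum_j|\xi_j|$. Let $q(s)$ be the quadratic variation of the same expression with $B^D$ in place of $M$. Then $|[\mathcal N]_s-q(s)|\le x^2\Delta$. Let $\tau$ be the first time this difference reaches $1$, capped at $1$. The exponential martingale gives
\[
e^{-q(1)/2}=\E\exp\bigl(i\mathcal N_\tau+\tfrac12([\mathcal N]_\tau-q(1))\bigr).
\]
The integrand differs from $e^{i\mathcal N_1}$ by at most $3(1\wedge x^2\Delta)$. This proves the first bound.

For the second, let $n=\lceil\delta^{-5/12}\rceil$ and $y=n^{-2}$. Let $\tilde M$ be $M$ stopped when $|[M]_s-sD|$ reaches $y$. Let $x_j$ and $Q_j$ be the increments of $\tilde M$ and $[\tilde M]$ over $[(j-1)/n,j/n]$. Then $Q_j\le\Sigma:=D/n+2y\,\mathrm{Id}$. With independent standard Gaussian vectors $g_j$, put $z_j=(\Sigma-Q_j)^{1/2}g_j$. Integrating out the $g_j$ and using the exponential martingale,
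\[
\E\,e^{i\sum_j\xi_j\cdot(x_j+z_j)}=e^{-\frac12\sum_j\xi_j\cdot\Sigma\xi_j}.
\]
So, on an enlarged space, the $x_j+z_j$ are the increments of $B^D+\sqrt{2ny}\,B'$, where $B'$ is a standard Brownian motion.

On $\{\Delta<y\}$ we have $\tilde M=M$ and $\Sigma-Q_j\le4y\,\mathrm{Id}$. There, given $M$, the maximal partial sum of the $z_j$ has mean at most $C\sqrt{ny}$. By the Burkholder--Davis--Gundy inequality with exponent $10$, the largest oscillation of $\tilde M$ or $B^D$ over one of the $n$ intervals has mean at most $Cn^{-2/5}$. Altogether
\[
\dw(M,B^D)\le\delta/y+C\sqrt{ny}+Cn^{-2/5}\le C\delta^{1/6}.\qedhere
\]
\end{proof}

\subsection{The theorem on a network}

Now $F$ and $W$ take values in $\R^d$, and $A$, $K$ are given by \eqref{eq:netA}. The correctors depend linearly on $(F,W)$, so \eqref{eq:mart} defines a martingale in $\R^d$.

\begin{proposition}\label{prop:net}
The conclusion of Theorem \ref{thm:main} holds for this functional, with $\mu=m$, $\theta=1$, and $\Z$ replaced by any finite interval of integers.
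\end{proposition}

\begin{proof}
Fix $\delta\le1/4$. Let $\Xi=\{e_i+e_j:1\le i\le j\le d\}$, where $e_i$ are the coordinate vectors. A symmetric matrix is determined by the values of its quadratic form on $\Xi$, and these values can be prescribed freely.

For $\iota=(\xi,n)\in\Xi\times\{0,1,2,\dots\}$ apply Section \ref{sec:apriori} to the scalar data $2^{-n/2}(\xi\cdot F,\xi\cdot W)$, and mark the resulting objects with $\iota$. Their energies sum to at most $CK$. By Proposition \ref{prop:key} we can choose $t_k\in[2^k,2^{k+1}]$ with $\sum_{k,\iota}e^\iota(t_k)^2\le CK$. We write $\rho^\iota_k,v^\iota_k,\Delta^\iota_k$ for the values at $t=t_k$, and put
\[
M^k_s=2^{-k/2}M^{(t_k)}_{2^ks},\qquad \Theta_k=\sup_{s\le1}|A^k_s-M^k_s| .
\]
Given the starting point $z$, we remove three kinds of scales.

\emph{First kind:} those with $\E_z\Theta_k>\delta$. By \eqref{eq:mart}, $\Theta_k\le Ct_k^{-1/2}\sup_{s\le t_k}|\chi_{t_k}(Z_s)|$. An exponential time exceeds its mean with probability $1/e$. Hence Lemma \ref{lem:cap}, applied to each coordinate, gives $\sum_k\PR_m(\Theta_k>y)\le CK/y^2$ for all $y>0$. Consequently
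\[
\sum_km(\E_z\Theta_k>\delta)\le\frac2\delta\sum_k\E_m[\Theta_k;\Theta_k>\delta/2]\le\frac{CK}{\delta^2}.
\]

\emph{Second kind:} those for which $\rho^\iota_k(z)\ge1/2$ and $\E_z[1\wedge\Delta^\iota_k]>\delta$ for some $\iota$. By Lemma \ref{lem:qv} and Chebyshev's inequality, their mean number is at most $CK/\delta^2$.

\emph{Third kind.} We split the scales into blocks from left to right. If a block starts at $j$, its \emph{level} is the least $n\ge0$ such that $\rho_j^{(\xi,n)}(z)\ge3/4$ for all $\xi\in\Xi$. It exists by \eqref{eq:FK}. The next block starts at the first $k>j$ such that $|\rho_k^{(\xi,n)}(z)-\rho_j^{(\xi,n)}(z)|>\delta$ for some $\xi$, and we remove this $k$. The number of scales so removed is at most $\sum_\iota\cJ_\delta((\rho^\iota_k(z))_k)$. By Proposition \ref{prop:jump} its mean is at most $CK/\delta^2$.

Each remaining interval lies in one block, say with start $j$ and level $n$. Define the symmetric matrix $\tilde D$ by
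\[
\xi\cdot\tilde D\xi=2^{n+1}v_j^{(\xi,n)}(z),\qquad\xi\in\Xi .
\]
Let $D$ be its positive part and $\sigma^2=1+\tr D$. We claim that $\sigma^2\ge c2^n$. This is clear for $n=0$. If $n\ge1$, then $\rho_j^{(\xi,n-1)}(z)<3/4$ for some $\xi$. Jensen's inequality in \eqref{eq:FK} gives $\rho_j^{(\xi,n)}(z)<\sqrt{3/4}$, so that $\xi\cdot D\xi\ge\xi\cdot\tilde D\xi\ge c2^n$.

For $k$ in the block and $\xi\in\Xi$ we have $\rho_k^{(\xi,n)}(z)\ge1/2$ and $|v_k^{(\xi,n)}(z)-v_j^{(\xi,n)}(z)|\le4\delta$. Therefore, under $\PR_z$,
\[
\sup_{s\le1}|[M^k]_s-s\tilde D|\le C2^n\Bigl(\delta+\sum_{\xi\in\Xi}\Delta_k^{(\xi,n)}\Bigr).
\]
As $[M^k]_1\ge0$, the left side also bounds the negative part of $\tilde D$. So the same inequality holds for $D$, with the constant doubled. If $k$ was not removed, Lemma \ref{lem:clt} applies to $A^k/\sigma$, $M^k/\sigma$ and $D/\sigma^2$, with $C\delta$ in place of $\delta$. Take $\delta=c\eps$ for $\df$ and $\delta=c\eps^6$ for $\dw$.
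\end{proof}

\section{Proof of the Jump Inequality}\label{sec:proof}

\subsection{Approximation by networks}

\begin{lemma}\label{lem:approx}
Assume $(b.1)$--$(b.3)$ with $K>0$. There are networks with measures $m_n$ and functionals $\hat A^{(n)}$ of the form \eqref{eq:netA}, of energy at most $CK$, and random points $z_n$ of law $m_n$, defined on an extension of $\PR$, with the following property. Almost surely, the finite dimensional distributions at rational times of $\hat A^{(n)}$ under $\PR_{z_n}$ converge to those of $A$ under $\PR^{\omega_0}$.
\end{lemma}

\begin{proof}
\emph{Construction.} Take $h>0$ with $h\,\E_\mu|V|^2\le K$, and put $\ell=\sqrt{2h}$. Take a finite partition of $\Omega$, with cells $[\omega]$ and conditional expectation $\Pi$. Take also an odd map $q:\R^d\to\R^d$ with finite range and $|q(x)|\le|x|$. To \emph{refine} will mean to let the partitions increase to $\mathcal G$ and $q$ tend pointwise to the identity.

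The vertices are the cells of positive measure. For each value $(v,\tilde v,x)$ which $([\omega_0],[\omega_h],q(X_h))$ takes with positive probability, draw an edge of length $\ell$ from $v$ to $\tilde v$, whose mass is that probability. On it put $F=x/\ell$ and $\hat V=\Pi V(v)$. Let $z$ be the point at an independent uniform position on the edge $([\omega_0],[\omega_h],q(X_h))$. Then $z$ has law $m$, and $\|F\|^2\le K/2$.

For $u\in\cH$ put $\tilde u(\omega)=u([\omega])$. The Cauchy--Schwarz inequality on each edge gives
\[
h^{-1}\E_\mu[\tilde u(1-\mathbf P_h)\tilde u]\le\|u'\|^2,\qquad
|\av{\hat Vu}-\E_\mu[V\tilde u]|\le\sqrt{2K}\,\|u'\| .
\]
Since $h/(1-e^{-hx})\le1/x+h$ for $x>0$, $(b.3)$ yields $|\av{\hat Vu}|\le C\sqrt K\|u'\|$. By the Riesz theorem $\hat V=W'$ for a balanced $W$ with $\|W\|^2\le CK$. This defines $\hat A$.

\emph{The embedded chain.} Lift $Z$ to the universal cover. Let $\tau_0$ be the first time it is at a vertex, and $\tau_j$ the successive times at which it reaches a vertex different from the previous one. Put $v_j=Z_{\tau_j}$ and $x_j=\int_{Z[\tau_{j-1},\tau_j]}F$. All edges have length $\ell$. Hence the $\tau_j-\tau_{j-1}$ are i.i.d., with mean $h$ and variance $O(h^2)$, and are independent of $(v_j,x_j)_j$.

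By $(b.2)$, given the past, $(v_j,x_j)$ has the law of $([\omega_h],q(X_h))$ conditioned on $[\omega_0]=v_{j-1}$. So the characteristic functions of $S_j=\sum_{i=1}^j(x_i+h\Pi V(v_{i-1}))$ are obtained by applying to $1$ products of the contractions
\[
f\mapsto e^{ih\xi\cdot\Pi V}\,\Pi\,\E^{\,\cdot}\bigl[e^{i\xi\cdot q(X_h)}f(\omega_h)\bigr]
\]
of $L^2(\mu)$. These converge strongly as we refine. Thus the finite dimensional characteristic functions of $S$ given $v_0=[\omega]$ converge in $L^2(\mu)$ to those of
\[
S^h_j=X_{jh}+h\sum_{i<j}V(\omega_{ih})\qquad\text{under }\PR^\omega .
\]

\emph{The limit.} We first refine and then let $h\to0$. Let $\nu(s)$ be the number of $j\ge1$ with $\tau_j\le s$. Then $h\nu(s)\to s$ and $\tau_{\nu(s)}\to s$ in probability. Moreover $\hat A_s-S_{\nu(s)}\to0$ in $\PR_m$-probability, for three reasons.
\begin{itemize}
\item The incomplete first and last crossings contribute at most $\ell|F(Z_0)|+\ell|F(Z_s)|$, plus integrals of $\hat V(Z_u)$ over intervals of vanishing length. Both $F$ and $\hat V$ are bounded in $L^2$.
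\item Replacing $\hat V(Z_u)$ by the value of $\Pi V$ at the last visited vertex costs at most $s\,\E|\Pi V(\omega_h)-\Pi V(\omega_0)|$ in mean. This vanishes in the iterated limit by strong continuity.
\item The martingale $\sum_j(\tau_j-\tau_{j-1}-h)\Pi V(v_{j-1})$ has second moment $O(h)$ up to index $2s/h$.
\end{itemize}
On the other hand $S^h_j\to A_s$ in $L^2(\PR)$ when $h\to0$ and $jh\to s$.

Finally, $v_0$ is $[\omega_0]$ or $[\omega_h]$. The joint law of this choice and of $\nu$ depends only on $h$ and on the position of $z$ within its edge. Also $f(\omega_h)-f(\omega_0)\to0$ in $L^2(\PR)$ for each $f\in L^2(\mu)$. It follows that every finite dimensional characteristic function of $\hat A$ under $\PR_z$ converges in mean to that of $A$ under $\PR^{\omega_0}$. Integrate the mean error against a Gaussian weight in the frequencies, and choose a diagonal sequence along which it is summable for every finite set of rational times. Then almost surely the characteristic functions converge almost everywhere, which implies weak convergence.
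\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $K>0$ and, after rescaling $A$, $\theta=1$. Fix $\eps_0=\eps_0(d)>0$ such that
\begin{equation}\label{eq:eps0}
\df(0,B^D)>\eps_0\quad\text{and}\quad\dw(0,B^D)>\eps_0\qquad\text{whenever }\tr D=1 .
\end{equation}
It suffices to treat $\eps\le\eps_0$.

By right continuity both distances can be computed from rational times. Both are lower semicontinuous under convergence of the finite dimensional distributions at these times. For $\df$ this is clear. For $\dw$, take a weak limit of couplings on the countable product space.

Apply Proposition \ref{prop:net} to the $n$-th network of Lemma \ref{lem:approx}, with scales $|k|\le n$ and starting point $z_n$. Let $N_n$ be the number of removed scales and $N_\infty=\liminf N_n$. By Fatou's lemma $\E N_\infty\le C\eps^{-\kappa}K$.

Fix an outcome for which $N_\infty<\infty$ and the convergence in Lemma \ref{lem:approx} holds. Along a subsequence, the indicators of the removed sets converge pointwise to that of a set with at most $N_\infty$ elements. Let $I$ be a maximal interval of its complement and fix $j\in I$. For large $n$ let $D_n$ be the matrix assigned to the interval containing $j$. Each $k\in I$ eventually lies in that same interval.

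If $\tr D_n\to\infty$ along a subsequence, lower semicontinuity at scale $j$ contradicts \eqref{eq:eps0}. So $D_n$ has a limit point $D_I$. By lower semicontinuity again, $A^k$ under $\PR^{\omega_0}$ is $(\eps,1)$-close to $B^{D_I}$ for all $k\in I$.

The least number of scales that must be removed depends only on $\omega_0$, and we have shown that it is almost surely at most $N_\infty$. So we can take $N(\omega)=\E[N_\infty\mid\omega_0=\omega]$.
\end{proof}

\subsection{Optimality}\label{sec:sharp}

Let $\Omega=\{-1,1\}^{\mathbb N}$ with the uniform measure. Let the coordinates $\omega^j_t$, $j\ge1$, change sign independently at rate $2^{-j}$. We take $d=1$ and $V=0$.

\paragraph{The order $\eps^{-2}K/\theta$.}
Let $\delta$ be small, let $B$ be an independent standard Brownian motion, and put
\[
X_t=B_t+\delta\sum_{j=1}^n2^{j/2}(\omega^j_t-\omega^j_0),\qquad K=1+4n\delta^2 .
\]
For $1\le k\le n$, $X^k_1$ is a standard Gaussian plus an independent variable $U$ with
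\[
\E^\omega U=-\delta\sum_{j=1}^n2^{(j-k)/2}\bigl(1-e^{-2^{k-j+1}}\bigr)\omega^j .
\]
By symmetry in $\omega^k$, we have $|\E^\omega U|\ge\delta/2$ with $\mu$-probability at least $1/2$. Minkowski's inequality gives $\E^\omega|U|^{3/2}\le C\delta^{3/2}$. On this event, therefore, $|\operatorname{Im}\E^\omega e^{iX^k_1}|\ge\delta/4$.

Suppose that $X^k$ is then $(\eps,1)$-close in $\df$ to some $B^D$, with $\eps$ small. Since $\E^\omega|X^k_1|\le C$, the frequency $\xi=1$ forces $\sigma\le C$. The frequency $\xi=\sigma$ then forces $\eps\ge c\delta$. So for $\eps=c\delta/2$ the scale $k$ must be removed, and
\[
\E_\mu[N]\ge n/2\ge c'\eps^{-2}(K-1).
\]

\paragraph{The threshold $t/\log t$.}
For $\gamma>1$ put $X_t=\sum_j2^{j/2}j^{-\gamma/2}(\omega^j_t-\omega^j_0)$, so that $K=4\sum_jj^{-\gamma}<\infty$. With probability $1-e^{-1}>1/2$ the coordinate $k$ flips by time $2^k$, and then $X^k$ has a jump of size $2k^{-\gamma/2}$. With probability $e^{-1/2}>1/2$ no coordinate $j>k+1$ flips by that time, and then $\sup|X^k|\le C_\gamma k^{-\gamma/2}$. Hence $r_k\asymp k^{-\gamma/2}$.

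If $X^k/\sigma$ is sufficiently close to standard Brownian motion, the second event forces $\sigma\le C_\gamma k^{-\gamma/2}$. The jump then keeps $X^k/\sigma$ at a fixed distance from every continuous process. So $\inf_{k\ge1}\beta_k>0$.

\section{Diffusions in Random Environment}\label{sec:diff}

\subsection{The Environment Process}

Under $(a.1)$ the operator \eqref{eq:gen} is locally uniformly elliptic. The minimal diffusion therefore exists from every point. Its semigroup $\mathcal P^\omega_t$ has a positive symmetric density, and $p^{\tau_z\omega}_t(x,y)=p^\omega_t(x+z,y+z)$. See \cite{Stroock} and \cite[Sections 2.4 and 3.1]{CD}.

\begin{lemma}\label{lem:diff}
Under $(a.1)$ and $(a.2)$ the diffusion is almost surely conservative, and $(\tau_{X_t}\omega,X_t)$ satisfies $(b.1)$--$(b.3)$ with $V=0$ and $K=2\E_\mu[\tr a]$.
\end{lemma}

\begin{proof}
Let $\tau_\infty$ be the lifetime. Take a nonzero radial $f\in C_0^\infty(\R^d)$ and $u=f(\cdot/R)$. The spectral theorem gives $\int u(u-\mathcal P^\omega_tu)\,dx\le t\int\nabla u\cdot a^\omega\nabla u\,dx$. Averaging over $\omega$ and dividing by $R^{d-2}$,
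\[
\frac{R^2}2\,\E\Bigl[\int\bigl(f(x+X_t/R)-f(x)\bigr)^2dx;\,t<\tau_\infty\Bigr]+R^2\,\PR(\tau_\infty\le t)\int f^2
\le\frac td\,\E_\mu[\tr a]\int|\nabla f|^2 .
\]
Letting $R\to\infty$ gives $\PR(\tau_\infty\le t)=0$ and, by Fatou's lemma, $(b.3)$. The symmetry and the covariance of the density give $(b.1)$ and the identity in law in $(b.2)$. Strong continuity holds because bounded functions which are continuous along orbits are dense in $L^2(\mu)$.
\end{proof}

\begin{lemma}\label{lem:anti}
Assume $(a.1)$, $(a.2)$ and $\E_\mu[\Phi_\gamma(\Gamma_-)]\le M$ with $0\le\gamma<1$. For unit vectors $\xi$, $t\ge2$ and $r\ge1$,
\[
\PR(|\xi\cdot X_t|\le r)\le C_{d,M}\bigl(r^2t^{-1}\log^\gamma t\bigr)^{1/4}+K/t .
\]
\end{lemma}

\begin{proof}
Here constants may depend on $M$. Put $\delta^2=r^2t^{-1}\log^\gamma t$. We may assume $\delta\le1$, and we set $l=\delta^{-1/2}$. In orthonormal coordinates with first axis $\xi$, let $Q=[-2r,2r]\times[-2t,2t]^{d-1}$. Let $\tilde Q$ be $Q$ stretched by the factor $l$ along $\xi$, and put $S=\int_{\tilde Q}\lambda^{-1}(\tau_x\omega)\,dx$.

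The function $u=\mathcal P^\omega_t1_Q$ satisfies $0\le u\le1$, $\int u\le|Q|$ and $\int\nabla u\cdot a^\omega\nabla u\le|Q|/t$. Comparing averages on each line parallel to $\xi$,
\[
\frac1{|Q|}\int_Qu\le\frac1l+\frac{4r}{|Q|}\int_{\tilde Q}|\nabla u|\le\frac1l+4r\Bigl(\frac S{t|Q|}\Bigr)^{1/2}.
\]
The function $\Phi_\gamma$ is increasing and subadditive. Covering $\tilde Q$ by unit balls gives $\E_\mu\Phi_\gamma(S)\le Cl|Q|$. So, outside an event of probability $C/l$, we have $\Phi_\gamma(S)\le l^2|Q|$, and hence $S\le Cl^2|Q|\log^\gamma t$. By stationarity,
\[
2^{-d}\,\PR(|\xi\cdot X_t|\le r,\ |X_t|\le t)\le\E_\mu\frac1{|Q|}\int_Qu\le C/l+Cl\delta\le C\sqrt\delta .
\]
Finally $\PR(|X_t|>t)\le K/t$.
\end{proof}

\subsection{Proofs of the applications}

\begin{proof}[Proof of Corollary \ref{cor:det}]
Extend $a$ periodically from $3Q$, and let $\Omega$ be the corresponding torus with normalized Lebesgue measure. By Lemma \ref{lem:diff}, Theorem \ref{thm:main} applies with energy $2K$. Restricting to $x\in Q$ costs a factor $3^d$.

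The periodic diffusion and the stopped one agree until the exit from $3Q$, which requires a displacement of at least $R$. Remove also the scales $k$ for which the probability of exit by time $2^k$ exceeds $\eps$. By Lemma \ref{lem:max} their mean number is at most
\[
C\eps^{-1}\sum_{2^k\le R^2/\theta}K2^k/R^2\le C\eps^{-1}K/\theta .
\]
At the remaining scales both distances change by at most $2\eps$. Replace $\eps$ by $\eps/3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lim}]
(i) We treat $t\to\infty$; the other case is identical. For almost all $\omega$ and every $j\ge1$ there is $D_j$ such that $A^k$ is $(1/j,1)$-close in $\dw$ to $B^{D_j}$ for all large $k$. Put $\sigma_j^2=1+\tr D_j$. If $\sigma_j\ge\sigma_i$, the triangle inequality gives
\[
\dw(B^{D_i}/\sigma_j,B^{D_j}/\sigma_j)\le1/i+1/j .
\]
Fixing $i>1/\eps_0$, we see from \eqref{eq:eps0} that the $\sigma_j$ are bounded. Let $D$ be a limit point of $(D_j)$. Then
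\[
\limsup_{k\to\infty}\dw(A^k,B^D)\le\inf_j\bigl(\sigma_j/j+\dw(B^{D_j},B^D)\bigr)=0 .
\]
For $t=c2^k$ with $1/2<c\le1$ we have $t^{-1/2}A_{ts}=c^{-1/2}A^k_{cs}$, and Brownian scaling finishes the proof.

(ii) Let $f(\omega)=e^{-\xi\cdot D(\omega)\xi/2}$. The Markov property at time $1$ gives $\mathbf P_1f=f$, so $f(\omega_1)=f(\omega_0)$ almost surely. Since $p_1^\omega>0$ and the medium is ergodic, $f$ is constant. If $\E_\mu[\lambda^{-1}]<\infty$, Lemma \ref{lem:anti} with $\gamma=0$ and $r=\delta\sqrt t$ gives $\PR(|\xi\cdot B^D_1|<\delta)\le C_{d,M}\sqrt\delta$ for every unit vector $\xi$. Hence $\xi\cdot D\xi>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:below}]
(i) Let $\eps\le1/8$ and apply Theorem \ref{thm:main} with $\dw$ and $\theta=\eps^2r^2$. Suppose that $k$ is not removed and that $r_k\ge r$. By Doob's inequality, $\sup|B^D|\ge5\sigma$ has probability at most $1/25$. Hence $\PR^\omega(\sup|A^k|\ge6\sigma)<1/2$, so that $r<6\sigma$ and $\tr D/\sigma^2\ge1-36\eps^2$. Normalizing the trace to one gives $\beta_k\le C\eps$. Replacing $\eps$ by $c\eps$ proves (i).

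(ii) Constants may now depend on the law of the medium. Let $n$ run over the powers of two and put $T=2^{(d+1)n}$. Define
\[
a_n(\omega)=a(\omega)\quad\text{if }\int_{|x|<2}\Lambda(\tau_x\omega)\,dx\le T,\qquad a_n(\omega)=\mathrm{Id}\quad\text{otherwise.}
\]
This medium satisfies $(a.1)$. Averaging over translations in the unit ball,
\[
K_n:=2\E_\mu[\tr a_n]\le C+C\,\E_\mu[\Gamma_+;\Gamma_+\le T]\le Cn^\alpha .
\]
By subadditivity of $\Phi_\alpha$, we have $a_n^\omega=a^\omega$ on the ball $\{|x|<2^n\}$ outside an event of probability $C2^{nd}/\Phi_\alpha(T)$. By Lemma \ref{lem:max}, the diffusion for $a_n$ leaves this ball by time $2^n$ with annealed probability at most $CK_n2^{-n}$. Both bounds are summable in $n$. So, for almost all $\omega$, the total variation distance between the laws of the two diffusions on $[0,2^n]$ tends to zero. In particular there is no explosion. Moreover, for $n/2<k\le n$ we may compute $\beta_k$ with $a_n$, at the price of an error which tends to zero.

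Choose $\gamma<\gamma'<1-\alpha$ and $r=n^{-\gamma'/2}$. Lemma \ref{lem:anti} applies to $a_n$ with $M$ independent of $n$. It gives $\mu(r_k<r)\le Cn^{-(\gamma'-\gamma)/4}$ for $n/2<k\le n$ and $n$ large. Together with (i) we obtain, for the medium $a_n$,
\[
\frac1n\,\E_\mu\#\{k\in(n/2,n]:\beta_k>\eps\}\le C\eps^{-14}n^{\alpha+\gamma'-1}+Cn^{-(\gamma'-\gamma)/4}.
\]
The right side is summable over the powers of two. Hence, almost surely, $\{k:\beta_k>\eps\}$ has density zero for every rational $\eps>0$. A diagonal argument gives a set of density one along which $\beta_k\to0$.
\end{proof}

\end{document}
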